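\documentclass[10pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb}
\usepackage[mathscr]{euscript}

\numberwithin{equation}{subsubsection}
\theoremstyle{definition}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{definition}[subsubsection]{Definition}

\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Shv}{\mathrm{Shv}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\ICoh}{\mathrm{IndCoh}}
\newcommand{\QLisse}{\mathrm{QLisse}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\HL}{\mathrm{HL}}
\newcommand{\Poinc}{\mathrm{Poinc}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\mathrm{ad}}
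\newcommand{\LG}{{\check G}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\QQ}{\mathscr{Q}}
\newcommand{\UU}{\mathscr{U}}
\newcommand{\WW}{\mathscr{W}}
\newcommand{\YY}{\mathscr{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\simto}{\overset{\sim}{\rightarrow}}

\title{Hecke Transitivity and Geometric Langlands in Good Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $\ell$-adic geometric Langlands equivalence, with Hecke-lisse sheaves on the automorphic side, for semisimple groups in every very good characteristic and for $\GL_n$ in every characteristic. The characteristic may divide the order of the Weyl group. In particular, every irreducible local system has an essentially unique Hecke eigensheaf. The main step is to show that specialization from characteristic zero is conservative.
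\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the theorem}

\subsubsection{} Let $k$ be any algebraically closed field of characteristic $p>0$. Let $X$ be a smooth proper connected curve over $k$ of genus at least one, and let $G$ be a connected reductive group. Sheaves have coefficients in $\ee=\overline{\mathbf Q}_\ell$ with $\ell\neq p$, and $\Shv$ denotes the category of ind-constructible sheaves of \cite[\S1.1]{AGKRRV1}.

\subsubsection{The hypothesis on $p$} Consider the reductive groups for which $p$ is good, the derived group is simply connected, and the Lie algebra has a nondegenerate invariant symmetric bilinear form. We call $G$ \emph{standard} if it is the quotient of such a group by a finite central subgroup of order prime to $p$. Examples are:
\begin{itemize}
\item $\GL_n$, for every $p$;
\item every semisimple group for which $p$ is very good. This allows $p\ge3$ in types $B$, $C$, $D$ of any rank, $p\ge5$ in types $G_2$, $F_4$, $E_6$, $E_7$, and $p\geq7$ in type $E_8$.
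\end{itemize}

\subsubsection{The two categories} An object $\FF\in\Shv(\Bun_G)$ is \emph{Hecke-lisse} if
\[
H_V(\FF)\in\Shv(\Bun_G)\otimes\QLisse(X)\subset\Shv(\Bun_G\times X)
\]
for every representation $V$ of $\LG$. Every Hecke eigensheaf has this property. The Hecke-lisse objects form a full subcategory $\Shv_\HL(\Bun_G)$, the image of Beilinson's projector $\PP$. It is a module over $\QCoh(\LS_\LG)$, where $\LS_\LG$ is the stack of local systems with restricted variation. We write $\Poinc$ for the vacuum Poincar\'e series, and we embed $\QCoh(\LS_\LG)$ in $\ICoh_\Nilp(\LS_\LG)$ as in \cite[\S1.3]{GR}.

\begin{theorem}\label{thm:main}
Suppose that $G$ is standard. There is a $\QCoh(\LS_\LG)$-linear equivalence
\[
\Shv_\HL(\Bun_G)\simto\ICoh_\Nilp(\LS_\LG)
\]
which sends $\PP(\Poinc)$ to the structure sheaf.
\end{theorem}

\begin{corollary}\label{cor:eigen}
Suppose that $G$ is standard, and let $\sigma$ be an irreducible $\LG$-local system on $X$. The category of Hecke eigensheaves with eigenvalue $\sigma$ is equivalent to $\Vect$. It is generated by a nonzero perverse sheaf.
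\end{corollary}

\subsection{Earlier work}

\subsubsection{} In characteristic zero the equivalence is the theorem of \cite{GLC}. Its formulation for $\ell$-adic sheaves is due to \cite{AGKRRV1}, which works under four hypotheses on $p$ (see \S14.4.1 and \S D.1.1 there). Under these hypotheses $\Shv_\HL(\Bun_G)$ is the category $\Shv_\Nilp(\Bun_G)$ of sheaves with nilpotent singular support. One of them asks for an invariant form which stays nondegenerate on the center of every Levi subalgebra. For $\GL_n$ or $\mathrm{Sp}_{2n}$ this forces $p>n$.

\subsubsection{} Under the same hypotheses, D.~Gaitsgory and S.~Raskin \cite{GR} obtained an equivalence onto a union of connected components of $\LS_\LG$, and conjectured that every component occurs. They proved this for $\GL_n$, where eigensheaves had been constructed in every characteristic in \cite{FGV,Ga}.

Their conjecture was recently proved in \cite{OAI} in two regimes. Over $\overline{\mathbf F}_q$, the four hypotheses are assumed. Over a general field it is assumed, in addition, that $p$ is very good and does not divide $|W|$. We use nothing from \cite{OAI}, and compare only the statements.

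\subsubsection{} All of these equivalences therefore require $p$ to grow with the rank. Theorem \ref{thm:main} does not. Its new cases include symplectic and spin groups of arbitrary rank in characteristic $3$, the groups $E_6$ and $E_7$ in characteristic $5$, the group $E_8$ in characteristic $7$, and $\GL_n$ for $p\le n$.

\subsubsection{What is not proved} We do not treat non-standard groups. The example in \S\ref{ex:bad} shows where the argument stops. Also, for the new primes we do not identify $\Shv_\HL(\Bun_G)$ with $\Shv_\Nilp(\Bun_G)$. Corollary \ref{cor:eigen} does not depend on this distinction.

\subsection{Outline of the proof}

\subsubsection{} Lift $X$ to a valuation ring $R$ whose fraction field $K$ is algebraically closed of characteristic zero. Let
\[
\CC_K\subset\Shv_\HL(\Bun_{G,K})
\]
be the direct factor corresponding to the local systems which come from the special fiber. Nearby cycles give a functor $\Psi:\CC_K\to\Shv_\HL(\Bun_{G,k})$. In general, nearby cycles can kill a nonzero local system, for example a Kummer sheaf of order $p$ on $\mathbf G_m$. The bulk of the paper shows that this cannot happen here.

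\begin{theorem}\label{thm:cons}
If $G$ is standard, then $\Psi$ is conservative on $\CC_K$.
\end{theorem}

\subsubsection{} Our strategy is taken from K.~Lin's proof of a ULA property on Zastava spaces \cite[\S5]{Lin}. He checks acyclicity on an open set where a bound on singular support gives transversality, and then moves every other point into that set by Hecke correspondences.

We do the same on the stack $\YY$ of $G$-bundles with an Iwahori structure at one point. The relevant class of sheaves is specified in Definition \ref{def:HL}.

\begin{lemma}\label{lem:transitivity}
Suppose that $\Psi$ kills a nonzero constructible sheaf on $\YY_K$ which is Hecke-lisse over $R$. Then it kills one whose stalk at some generic point of $\YY_K$ is nonzero.
\end{lemma}

\begin{lemma}\label{lem:generic}
Let $G$ be standard, and let $\FF$ be a constructible sheaf on $\YY_K$ which is Hecke-lisse over $R$. If the stalk of $\FF$ at some generic point is nonzero, then $\Psi\FF\neq0$.
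\end{lemma}

\subsubsection{} The bound needed for Lemma \ref{lem:generic} is Proposition \ref{prop:micro}. It says that on every ball of radius less than one, the Fourier transform of the nearby cycles of $\FF$ is supported on nilpotent Higgs fields. A generic bundle has no nonzero nilpotent Higgs field, and it follows that $\FF$ is constant on its residue ball.

To exclude a Higgs field $A$ which is not nilpotent, we perform a Hecke modification and undo it at a nearby point. The counit of this pair of operations localizes to the zeros of a vector field on an orbit in the affine Grassmannian. One group of zeros contributes a nonzero Euler number, while the Hecke-lisse condition forces its contribution to vanish. These zeros need not be isolated, which is what permits $p$ to divide $|W|$.

\subsubsection{} Finally, in \S\ref{sec:main} we use the kernel $\Delta_!\ee$ of miraculous duality to build an inverse to $\Psi$.

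\subsection{Attributions}

\subsubsection{} The specialization functor, and the use of $\Delta_!\ee$ in \S\ref{sec:main}, come from \cite{GR}. The cotangent calculation for Hecke modifications at a moving point goes back to \cite{NY}, and its use to detect non-nilpotent Higgs fields to \cite{AGKRRV1}. Measuring ramification on balls of varying radius is the method of Abbes and Saito \cite{AS}. Proposition \ref{prop:stable} adapts the usual proof that the global nilpotent cone is isotropic \cite{Lau,Gi}. The new ingredient is the counit argument of \S\ref{sec:micro}.

\section{Specialization}

\subsubsection{} This section fixes notation and states the results that we import. We suppress Tate twists. A sheaf on a stack is called constructible if it is so on every quasi-compact open substack.

\subsection{Nearby cycles}

\subsubsection{} Choose a complete algebraically closed valued field $K\supset W(k)$ with residue field $k$ and $|K^\times|=\mathbf R_{>0}$. Let $R$ be its valuation ring. Lift $X$ to $W(k)$ and extend scalars to $R$. From now on $X$ and $\Bun_G$ are over $R$, and subscripts $K$ and $k$ denote their fibers.

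\subsubsection{} Let $Y$ be finitely presented over $R$, with fibers $j:Y_K\to Y$ and $i:Y_k\to Y$. By \cite{HS}, the functor $j_*$ identifies constructible sheaves on $Y_K$ with constructible sheaves on $Y$ which are ULA over $R$. The functor $\Psi=i^*j_*$ is perverse $t$-exact. It commutes with smooth pullback, proper pushforward and exterior products.

We extend $j_*$ and $\Psi$ to ind-constructible sheaves on stacks by continuity and smooth descent. We write $\FF_R=j_*\FF$, and call objects of this form ULA.

\subsection{The Hecke formalism}

\subsubsection{} The action of $\QCoh(\LS_\LG)$ on Hecke-lisse objects, and the projector $\PP$, are constructed in \cite[\S8, \S13]{AGKRRV1} from the Hecke action alone. They involve no hypothesis on $p$. The functor $\PP$ is a colimit of functors which apply a Hecke functor, tensor with a lisse sheaf on a power of $X_k$, and integrate over that power. It takes values in $\Shv_\HL$, and it is the identity on $\Shv_\HL$.

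\subsubsection{}\label{sss:hecke} Lisse sheaves on powers of $X_k$ lift uniquely to $R$. This identifies the stack $\LS_\LG$ of $X_k$ with a union of components of the corresponding stack for $X_K$, and $\CC_K$ is the resulting direct factor. It also defines $\PP$ over $R$. On the generic fiber, this $\PP$ is the projector onto $\CC_K$.

The Satake sheaves are ULA over $R$, and their supports are proper over $\Bun_G$. Hence Hecke functors and $\PP$ preserve ULA objects and commute with $\Psi$, and
\[
\Psi:\CC_K\to\Shv_\HL(\Bun_{G,k})
\]
is $\QCoh(\LS_\LG)$-linear. See \cite[\S\S3, 4, 6]{GR}.

\subsection{Three theorems}\label{ss:inputs}

\subsubsection{} We use the following results.
\begin{itemize}
\item[(I)] Over $K$ we have $\Shv_\HL=\Shv_\Nilp$ \cite{AGKRRV1}. There is a $\QCoh(\LS_\LG)$-linear equivalence $\CC_K\simeq\ICoh_\Nilp(\LS_\LG)$ which sends $\PP(\Poinc)$ to the structure sheaf (\cite{GLC} and \cite[\S2]{GR}). For irreducible $\sigma$, the generating eigensheaf is perverse up to a shift \cite{FR}.
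\item[(II)] Let $\Delta$ be the diagonal of $\Bun_G$. Over $K$, the object $(\id\boxtimes\PP)(\Delta_!\ee)$ belongs to the full subcategory
\[
\Shv(\Bun_{G,K})\otimes\CC_K\subset\Shv(\Bun_{G,K}\times\Bun_{G,K}).
\]
This is the K\"unneth property of \cite[\S3]{AGKRRV2}.
\item[(III)] The sheaves $\Delta_!\ee$ and $\Poinc$, formed over $R$, are ULA \cite[\S\S5--7]{GR}.
\end{itemize}

\subsubsection{Remark} Statements (I) and (II) take place in characteristic zero. The restriction on $p$ in \cite{GR} is inherited from the theory of $\Shv_\Nilp$ in \cite{AGKRRV1}, and (III) does not depend on that theory: it is a geometric statement, proved using Drinfeld's compactifications and the contraction principle. We use (II) and (III) only in \S\ref{ss:inverse} and after. They are not needed for Theorem \ref{thm:cons}, nor for the existence of eigensheaves.

\section{Hecke transitivity}

\subsubsection{} Here we prove Lemma \ref{lem:transitivity}. The group $G$ is arbitrary in this section.

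\subsection{Iwahori level}

\subsubsection{} Fix $x_0\in X(R)$ and put $X^\circ=X\setminus x_0$. Let $\YY$ be the stack of $G$-bundles with a Borel reduction at $x_0$. For a coweight $\lambda$, let $\HH^\lambda$ classify triples $(E,E',x)$ where $x\in X^\circ$ and $E'$ is a modification of $E\in\YY$ at $x$ of type exactly $\lambda$. Both projections $\HH^\lambda\to\YY\times X^\circ$ are smooth and separated, with fibers the corresponding orbits in the affine Grassmannian. Define
\[
H_\lambda:\Shv(\YY_K)\to\Shv(\YY_K\times X^\circ_K)
\]
by $*$-pullback along $E$ followed by $!$-pushforward along $(E',x)$.

\begin{definition}\label{def:HL}
A sheaf $\FF$ on $\YY_K$ is \emph{Hecke-lisse over $R$} if, for every $\lambda$, the object $H_\lambda(\FF)$ lies in the localizing subcategory generated by the objects $\cA\boxtimes L_K$. Here $\cA\in\Shv(\YY_K)$, and $L$ is a lisse sheaf on the $R$-scheme $X^\circ$.
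\end{definition}

\subsubsection{}\label{sss:pullback} The pullback to $\YY_K$ of any $\FF\in\CC_K$ is Hecke-lisse over $R$. Indeed, $H_V(\FF)$ belongs to $\CC_K\otimes\QLisse(X_k)$. The category $\QLisse(X_k)$ is generated by lisse sheaves because the genus is positive. Finally, the kernel of $H_\lambda$ is a finite extension of shifts of Satake sheaves.

\subsubsection{} For each simple affine reflection there is a $\mathbf P^1$-bundle $\pi_i:\YY\to\YY_i$ onto a stack of bundles with parahoric structure at $x_0$. The functor $\pi_i^*\pi_{i,*}$ preserves constructibility. It commutes with $\Psi$, because $\pi_i$ is smooth and proper. It commutes with each $H_\lambda$, because the two operations take place at different points of $X$.

\subsection{Proof of Lemma \ref{lem:transitivity}}

\subsubsection{} Among the nonzero constructible sheaves which are Hecke-lisse over $R$ and killed by $\Psi$, choose $\FF$ whose support has the largest dimension. Let $\Sigma$ be an irreducible component of the support having this dimension. We will show that $\Sigma$ is a connected component of $\YY_K$.

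\subsubsection{Step one} We claim that $\Sigma$ is a union of fibers of each $\pi_i$. Otherwise $\Sigma\to\pi_i(\Sigma)$ is generically finite. By maximality of the dimension, the fiber over the generic point of $\pi_i(\Sigma)$ meets the whole support of $\FF$ in a finite set. Hence $\pi_{i,*}\FF$ has a nonzero stalk at that point. Then the support of $\pi_i^*\pi_{i,*}\FF$ has dimension greater than $\dim\Sigma$, contrary to the choice of $\FF$.

\subsubsection{Step two} We claim that $\Sigma$ is stable under the neutral component of $\Bun_{Z_G^0}$. For a central coweight $\lambda$, the functor $H_\lambda$ is pullback along a translation. By Definition \ref{def:HL}, the restriction of $H_\lambda(\FF)$ to each curve $\{y\}\times X_K^\circ$ is lisse. So the set of $K$-points where $\FF$ has a nonzero stalk is stable under twisting by $\lambda\cdot(x-x')$, for $x,x'\in X^\circ(K)$. These twists generate the $K$-points of the neutral component. A connected group which preserves the support preserves each of its irreducible components.

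\subsubsection{End of the proof} Take two $K$-points of the same component of $\YY_K$. The map $Z_G^0\to G/[G,G]$ is an isogeny. So after a central twist as in step two, the two points induce isomorphic $G/[G,G]$-bundles. By uniformization \cite{DS,He}, they then differ by a point of the affine flag variety of $[G,G]$ at $x_0$.

This point lies in the neutral component, since $\pi_1([G,G])\to\pi_1(G)$ is injective. Hence the two points are joined by a chain of fibers of the maps $\pi_i$. By steps one and two, if one of them lies in $\Sigma$ then so does the other. \qed

\section{A microlocal estimate}\label{sec:micro}

\subsubsection{} From now on $G$ is standard, and we identify $\fg_k$ with its dual by an invariant form $(-,-)$. In this section $\FF$ is a constructible sheaf on $\YY_K$ which is Hecke-lisse over $R$. Write $\LL$ for an Artin--Schreier sheaf on $\mathbf A^1_k$, and $\LL(f)$ for its pullback along a function $f$.

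\subsection{Statement of the estimate}

\subsubsection{Dilatations} Fix a nonzero element $\varpi$ of the maximal ideal of $R$. Let $Y$ be a smooth $R$-scheme and $Y'\subset Y$ a smooth closed $R$-subscheme with ideal $I$. Put
\[
Y^\flat=\mathrm{Spec}_Y\,\mathscr O_Y[I/\varpi].
\]
This is a smooth $R$-scheme with generic fiber $Y_K$. Its special fiber is the normal bundle of $Y'_k$ in $Y_k$. A map of pairs induces a map of dilatations, which on special fibers is the derivative.

\subsubsection{}\label{sss:chart} Choose a quasi-compact open substack of $\YY$. For $N\gg0$, its preimage $U$ in the stack of bundles trivialized to order $N$ at $x_0$ is a smooth $R$-scheme. It is a torsor over the chosen substack for a smooth group scheme $J$. The functors $H_\lambda$ make sense with this deeper level structure, and they commute with pullback from $\YY$. We keep the notation $\FF$ for the pulled back sheaf.

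Fix $E\in U(R)$, and let $U^\flat$ be the dilatation along $E$. Its special fiber is the vector space
\[
\TT=H^1(X_k,\fg_E(-Nx_0)),\qquad \TT^*=H^0(X_k,\fg_E\otimes\omega(Nx_0)).
\]
Let $\FF^\flat$ be the ULA extension of $\FF$ to $U^\flat$, and let $\nu$ be its restriction to $\TT$. For $A\in\TT^*$ put
\[
\mu_A=\Gamma_c(\TT,\nu\otimes\LL(A)).
\]
These complexes are the stalks of the Fourier transform of $\nu$.

\begin{proposition}\label{prop:micro}
If $\mu_A\neq0$, then $A$ belongs to $T^*_E\YY_k\subset\TT^*$, and the value of $A$ at every point of $X_k^\circ$ is nilpotent.
\end{proposition}

\subsubsection{} The first assertion is formal. The dilatation $J^\flat$ of $J$ along its identity acts on $U^\flat$. On the special fiber, this is the action of $\mathrm{Lie}(J_k)$ on $\TT$ by translations. By smooth base change, $\nu$ is invariant under these translations. So $\mu_A=0$ unless $A$ annihilates them, that is, unless $A\in T^*_E\YY_k$. The rest of the section proves the second assertion.

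\subsubsection{Example} Take $G=\mathbf G_m$. The sheaf $H_1(\FF)$ is the pullback of $\FF$ along translation by the Abel--Jacobi map. On the ball of radius $|\varpi|$ around a point $x$, its nearby cycles are therefore $\nu(u\pm\tau v_x)$, where $v_x\in\TT$ is the derivative of that map. They must be constant in $\tau$. Since $\langle A,v_x\rangle$ is the value of $A$ at $x$, this forces $\mu_A=0$ unless $A$ vanishes at $x$.

\subsection{The correspondence}

\subsubsection{} Fix $x\in X^\circ(R)$ and a coweight $\lambda$; they will be chosen in \S\ref{ss:choice}. Let $d$ be the dimension of the orbit of type $\lambda$. Let $\WW$ classify the data $(E_2,E',E_1,x')$, where:
\begin{itemize}
\item $E_2\in U$, and $E'$ is a modification of $E_2$ of type $\lambda$ at $x$;
\item $x'\in X^\circ$, and $E'$ is a modification of $E_1$ of type $\lambda$ at $x'$.
\end{itemize}
This is a smooth $R$-scheme. Write $p_1$, $p_2$ and $\tau$ for the maps given by $E_1$, $E_2$ and $x'$. Define
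\[
\QQ=(p_2,\tau)_!\,p_1^*\FF\in\Shv(U_K\times X^\circ_K).
\]
This object is obtained from $H_\lambda(\FF)$ by a pullback and a $!$-pushforward in the first variable. Hence it lies in the localizing subcategory generated by the objects $\cA\boxtimes L_K$, with $L$ lisse over $R$.

\subsubsection{The counit} Let $D\subset\WW$ be the closed subscheme where $x'=x$ and the two modifications coincide. On $D$ we have $p_1=p_2$, and this map $D\to U$ is smooth of relative dimension $d$. Restriction to $D$, followed by the trace, gives a morphism
\[
\epsilon:\QQ|_{U_K\times\{x\}}\to\FF[-2d].
\]

\subsubsection{} Let $Z\subset D$ be the fiber over $E$. It is the space of modifications of $E$ of type $\lambda$ at $x$. Let $\WW^\flat$ be the dilatation of $p_1^{-1}(U)\subset\WW$ along $Z$. Let $X^\flat$ be the dilatation of $X^\circ$ along $x$, with special fiber the line $\bL$. We obtain maps $p_1,p_2:\WW^\flat\to U^\flat$ and $\tau:\WW^\flat\to X^\flat$. Put
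\[
\QQ^\flat=(p_2,\tau)_!\,p_1^*\FF^\flat\in\Shv(U^\flat\times X^\flat).
\]
The scheme $D\times_UU^\flat$ is closed in $\WW^\flat$ and smooth over $U^\flat$. So the recipe for $\epsilon$ also gives a morphism
\[
\epsilon^\flat:\QQ^\flat|_{U^\flat\times\{x\}}\to\FF^\flat[-2d].
\]

\begin{lemma}\label{lem:factor}
There is a morphism $\phi:\QQ^\flat_k\to\GG$ on $\TT\times\bL$ with the following properties.
\begin{itemize}
\item[(i)] The object $\GG$ lies in the localizing subcategory generated by sheaves pulled back from $\TT$.
\item[(ii)] The special fiber of $\epsilon^\flat$ factors through the restriction of $\phi$ to $\TT\times\{0\}$.
\end{itemize}
\end{lemma}

\subsubsection{Proof} Extension by zero from $p_1^{-1}(U)$ gives a map $\QQ^\flat_K\to\QQ$. By adjunction we get $\QQ^\flat\to j_*\QQ$ on $U^\flat\times X^\flat$. Let $\phi$ be its special fiber.

The nearby cycles of $\cA\boxtimes L_K$ on $U^\flat\times X^\flat$ are $\Psi(\cA)\boxtimes L|_{\bL}$. The second factor is constant, because $\bL$ maps to a single point of $X_k$. This proves (i).

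For (ii), consider the composite
\[
\QQ^\flat|_{x}\to(j_*\QQ)|_{x}\to j_*(\QQ|_{x})\overset{\epsilon}{\longrightarrow}j_*\FF[-2d]=\FF^\flat[-2d].
\]
It agrees with $\epsilon^\flat$ on the generic fiber. Its target is a $*$-extension, so it agrees with $\epsilon^\flat$ everywhere. \qed

\subsection{Passage to the Fourier transform}

\subsubsection{} For the rest of this section everything is over $k$, and we drop that subscript from $Z$. The subscheme $D$ is a section of the map from $\WW$ which remembers only $(E_2,E')$. Let $S$ be the relative tangent bundle of this map, restricted to $Z$. Thus $S$ has rank $d+1$, and classifies first order deformations of $(E_1,x')$ with $E'$ fixed. The derivatives of $p_1$ and $\tau$ are fiberwise linear maps
\[
m:S\to\TT,\qquad\tau:S\to\bL.
\]
The second is surjective on each fiber, and we write $S_0$ for its kernel.

The special fiber of $\WW^\flat$ is the normal bundle of $Z$, which is $\TT\times S$. In these terms
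\[
p_2(u,v)=u,\qquad p_1(u,v)=u+m(v),
\]
and the special fiber of $D\times_UU^\flat$ is the locus $v=0$.

\subsubsection{} Fix $A\in\TT^*$ and set
\[
\KK=\tau_!\,\LL(-A\circ m)\in\Shv(\bL).
\]
Restriction to the zero section of $S_0$, followed by the trace on $Z$, gives a map
\[
\epsilon_A:\KK_0=\Gamma_c(S_0,\LL(-A\circ m))\to\Gamma_c(Z,\ee)\to\ee[-2d].
\]
Now tensor the objects of Lemma \ref{lem:factor} with $\LL(A)$, and take the $!$-pushforward along $\TT$. After the substitution $u\mapsto u-m(v)$, the object $\QQ^\flat_k$ becomes $\mu_A\otimes\KK$, and $\epsilon^\flat$ becomes $\id\otimes\epsilon_A$. We conclude:
\begin{itemize}
\item[$(\star)$] There is a morphism $\phi_A:\mu_A\otimes\KK\to\GG_A$ on $\bL$, whose target is a colimit of constant complexes, such that $\id\otimes\epsilon_A$ factors through the stalk of $\phi_A$ at $0$.
\end{itemize}

\subsubsection{} The restriction of $A\circ m$ to $S_0$ is a section $s$ of the rank $d$ bundle $S_0^*$ on $Z$. Let $\Fix\subset Z$ be its zero locus. Over $\Fix$ we have
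\[
A\circ m=c\cdot\tau
\]
for a function $c:\Fix\to\bL^*$. If $C\subset\Fix$ is open, closed and proper, then the localized Euler class of $s$ has a degree $e(s,C)\in\mathbf Z$ along $C$.

\begin{lemma}\label{lem:criterion}
Let $C\subset\Fix$ be open, closed and proper. Suppose that $c$ is a nonzero constant on the points of $C$, and that $e(s,C)\neq0$. Then $\mu_A=0$.
\end{lemma}

\subsubsection{Proof} The map $S\to Z\times\bL$ is a torsor under $S_0$. The $!$-pushforward of $\LL(-A\circ m)$ along it vanishes off $\Fix\times\bL$, and equals $\LL(-c\tau)[-2d]$ there. Therefore $\KK$ has a direct summand $\Gamma(C,\ee)\otimes\LL(-c\tau)[-2d]$. The class $1\in H^0(C,\ee)$ gives a morphism
\[
\iota:\LL(-c\tau)[-2d]\to\KK.
\]
Since $c\neq0$, we have $\Gamma(\bL,\LL(c\tau))=0$. So there are no nonzero maps from the compact object $\mu_A\otimes\LL(-c\tau)[-2d]$ to a colimit of constant complexes. By $(\star)$, it follows that
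\[
\id_{\mu_A}\otimes(\epsilon_A\circ\iota_0)=0.
\]

It remains to see that the scalar $\epsilon_A\circ\iota_0$ is nonzero. Restriction to the zero section of $S_0$ gives a map $\ee_\Fix[-2d]\to\ee_Z$ of sheaves on $Z$. It is the pullback along $s$ of a map
\[
\ee_{\{0\}}[-2d]\to\ee_{S_0^*}
\]
on the total space of $S_0^*$, where $\{0\}$ denotes the zero section. Up to a shift, this last map is the Fourier transform of the nonzero map $\ee_{S_0}\to\ee_{\{0\}}$. As $Z$ is connected, it is therefore a nonzero multiple of the Thom class. The pullback of the Thom class along $s$ is the localized Euler class. Hence $\epsilon_A\circ\iota_0$ is a nonzero multiple of $e(s,C)$. \qed

\subsection{Choice of the modification}\label{ss:choice}

\subsubsection{} Suppose that the value of $A$ at some point of $X_k^\circ$ is not nilpotent, and let $x$ be a lift of this point. To finish the proof of Proposition \ref{prop:micro}, we will find $\lambda$ and $C$ to which Lemma \ref{lem:criterion} applies.

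Choose a coordinate $t$ at $x$, put $O=k[[t]]$, and trivialize $E$ over $O$. Then
\[
Z=G(O)\cdot t^\lambda,\qquad A=a\,dt\quad\text{with }a\in\fg(O).
\]

\subsubsection{The section $s$} A point $z\in Z$ determines a lattice $\fg_z\subset\fg((t))$, and
\[
T_zZ=\fg(O)/(\fg(O)\cap\fg_z),\qquad (S_0)_z=\fg_z/(\fg(O)\cap\fg_z).
\]
The pairing $\mathrm{Res}\,(-,-)\,dt$ puts these spaces in perfect duality. Up to sign, $m$ sends $v\in(S_0)_z$ to the class in $\TT$ of its polar part. So $\langle A,m(v)\rangle=\pm\mathrm{Res}\,(a,v)\,dt$. Thus $s$ is, up to sign, the vector field on $Z$ defined by $a$. It vanishes at $z$ exactly when $a\in\fg_z$.

\subsubsection{The function $c$} Let $z=g\cdot t^\lambda$ be a zero of $s$. We can move the point $x'$ by replacing $t^\lambda$ with $(t-\varepsilon)^\lambda$. The resulting deformation of $E_1$ has polar part $\pm\mathrm{Ad}_g(d\lambda)/t$. Hence
\begin{equation}\label{eq:c}
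c(z)=\pm\big(\mathrm{Ad}_{g(0)}^{-1}a(0),\,d\lambda\big),
\end{equation}
with a sign independent of $z$.

\subsubsection{The coweight} Let $\xi\neq0$ be the semisimple part of $a(0)$. We may assume that $\xi\in\ft$. Since $G$ is standard, the centralizer of $\xi$ is a Levi subgroup $M$. We have $\fg=\fm\oplus\fm^\perp$, and $\ad\,a(0)$ is invertible on $\fm^\perp$. By successive approximation, we may change the trivialization so that $a\in\fm(O)$.

The form is nondegenerate on $\ft$, and $\ft$ is spanned by the differentials of coweights. So there is a coweight $\lambda$ with
\[
(\xi,d\lambda)\neq0.
\]
If $\alpha$ is a root of $M$, then $d\check\alpha$ is a commutator in $\fm$, so $(\xi,d\check\alpha)=0$. We may therefore change $\lambda$ by coroots of $M$, and arrange that $|\langle\alpha,\lambda\rangle|\le1$ for all roots $\alpha$ of $M$. Then
\[
Z_M=M(O)\cdot t^\lambda\subset Z
\]
is a partial flag variety of $M$. The vector field $s$ is tangent to it. Put $C=\Fix\cap Z_M$.

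\subsubsection{The Euler number} Let $z\in C$. The normal space to $Z_M$ at $z$ is
\[
\fm^\perp(O)/(\fm^\perp(O)\cap\fg_z),
\]
and the linearization of $s$ acts on it by $\pm\ad\,a$. This operator is bijective on $\fm^\perp(O)$. So it is surjective, and hence bijective, on this finite dimensional quotient.

It follows that near $C$ the normal component of $s$ cuts out $Z_M$ transversally. Hence $C$ is open and closed in $\Fix$, and it is proper. Deforming $Z$ to the normal bundle of $Z_M$, we see that $e(s,C)$ is the Euler number of the vector field $s|_{Z_M}$ on the projective variety $Z_M$. That is,
\[
e(s,C)=\chi(Z_M)=|W_M\cdot\lambda|\neq0.
\]

\subsubsection{End of the proof} Let $z=g\cdot t^\lambda\in C$ with $g\in M$. The element $\mathrm{Ad}_g^{-1}a(0)$ lies in the parabolic subalgebra of $\fm$ which stabilizes $t^\lambda$. It is the sum of $\xi$ and a nilpotent element $\eta$ of that subalgebra.

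The element $d\lambda$ is orthogonal to the nilradical of this parabolic, and is fixed by its Levi factor. The projection of $\eta$ to the Levi factor is conjugate to a sum of root vectors. Hence $(\eta,d\lambda)=0$, and (\ref{eq:c}) gives $c=\pm(\xi,d\lambda)\neq0$ on $C$. Lemma \ref{lem:criterion} now shows that $\mu_A=0$. This proves Proposition \ref{prop:micro}. \qed

\section{The very stable locus}

\subsubsection{} In this section we deduce Lemma \ref{lem:generic} from Proposition \ref{prop:micro}.

\subsection{Very stable bundles}

\subsubsection{} Following Laumon, call a $k$-point $E$ of $\YY$ \emph{very stable} if $T_E^*\YY_k$ contains no nonzero Higgs field which is nilpotent at every point of $X_k^\circ$.

\begin{proposition}\label{prop:stable}
The very stable points contain a dense open substack of $\YY_k$.
\end{proposition}

\subsubsection{Proof} Let $U$ be as in \S\ref{sss:chart}. Let $\NN\subset T^*U_k$ be the closed cone of nilpotent Higgs fields which come from $T^*\YY_k$. It suffices to show that $\dim\NN\le\dim U_k$. Indeed, the image in $U_k$ of the complement of the zero section in $\NN$ then has smaller dimension, because $\NN$ is conic.

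Let $Y$ be an irreducible component of $\NN$, with its reduced structure. At the generic point of $X_{k(Y)}$, the tautological Higgs field $A$ takes values in a single nilpotent orbit $G\cdot e$. Since $G$ is standard, the orbit map $G\to G\cdot e$ is separable. Moreover, the centralizer of $e$ lies in a parabolic subgroup $P$ with $e\in\fp^\perp$ \cite[\S\S2, 5]{Ja}. So there is an equivariant morphism $G\cdot e\to G/P$.

Applying this morphism to $A$ gives a generic reduction to $P$ which is defined over $k(Y)$ itself. It extends over the regular curve $X_{k(Y)}$, since $G/P$ is proper. After shrinking $Y$, we may assume that:
\begin{itemize}
\item $Y$ is smooth, and the reduction is defined on $X_k\times Y$;
\item $A$ takes values in $\fp^\perp$;
\item at $x_0$, the $P$-reduction and the Borel reduction have constant relative position.
\end{itemize}

The deformation of a point of $\YY_k$ along a tangent vector to $Y$ is then represented by a cocycle with values in $\fp$. Such a cocycle pairs to zero with $A$. So the Liouville form vanishes on $Y$, and hence so does the symplectic form. Therefore $\dim Y\le\dim U_k$. \qed

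\subsubsection{Example: a non-standard group}\label{ex:bad} Take $G=\mathrm{SL}_2$, $p=2$ and genus $g\ge2$. Then $\fg^*=\mathfrak{pgl}_2$, and an element of $\fg^*$ is nilpotent exactly when its trace is zero. Every bundle has at least a $(3g-3)$-dimensional space of Higgs fields, and the trace imposes at most $g$ conditions on them. So no bundle is very stable, and Proposition \ref{prop:micro} would not suffice in this case.

\subsection{Proof of Lemma \ref{lem:generic}}

\subsubsection{First reduction} Take a chart $U$ lying over the component of $\YY$ on which $\FF$ is generically nonzero, with $U_k$ nonempty. The closure in $U$ of a nowhere dense closed subset of $U_K$ meets $U_k$ in a nowhere dense subset. So we can choose $E\in U(R)$ such that:
\begin{itemize}
\item the reduction $E_k$ is very stable;
\item $E_k$ has a connected open neighborhood in $U$ on whose generic fiber the cohomology sheaves of $\FF$ are lisse.
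\end{itemize}
Let $\EE\neq0$ be the lowest cohomology sheaf of $\FF$ on this generic fiber. It suffices to show that the stalk of $R^0\Psi(\EE)$ at $E_k$ is nonzero.

By Proposition \ref{prop:micro}, the Fourier transform of $\nu$ is supported at the origin, for every $\varpi$. So $\nu$ is a constant complex. Passing to its lowest cohomology sheaf, we find that for every $\varpi$ the sheaf $R^0\Psi(\EE)$, formed on $U^\flat$, is constant on $\TT$.

\subsubsection{Second reduction} \'Etale coordinates centered at $E$ identify the tube of $E_k$ with the open unit polydisc. Write $B(\rho)$ and $B^-(\rho)$ for the closed and open polydiscs of radius $\rho$. If $|\varpi|=\rho$, then the tube of $\TT$ in $U^\flat$ is $B(\rho)$, and the tube of $0\in\TT$ is $B^-(\rho)$.

We use the comparison theorem for nearby cycles in degree zero \cite{Be2,Bo}. It says that the sections of $R^0\Psi(\EE)$ on $\TT$, and its stalk at $0$, are the spaces of sections of $\EE$ on these two tubes. Similarly, the stalk that we want is $H^0(B^-(1),\EE)$. So it suffices to prove that $\EE$ is constant on $B^-(1)$. By the first reduction, we know:
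\begin{itemize}
\item[$(\dagger)$] If $\rho<1$ and $\EE$ is constant on $B^-(\rho)$, then it is constant on $B(\rho)$.
\end{itemize}

\subsubsection{End of the proof} Choose a lattice in $\EE$, and consider the finite \'etale cover which trivializes its reduction modulo the maximal ideal. If this cover splits over $B(\rho)$, then the monodromy of $\EE$ on $B(\rho)$ is a pro-$\ell$ group. It is then trivial, because $H^1(B(\rho),\mathbf Z/\ell)=0$. Thus $\EE$ is constant on $B(\rho)$ if and only if the cover splits there.

Let $\rho_0$ be the supremum of the radii $\rho<1$ for which this happens. It is positive, because an \'etale cover splits near the point $E_K$. The sheaf $\EE$ is constant on $B^-(\rho_0)$.

Suppose that $\rho_0<1$. Since $\rho_0\in|K^\times|$, statement $(\dagger)$ applies, and the cover splits over $B(\rho_0)$. A section of an \'etale cover over the compact set $B(\rho_0)$ extends to a neighborhood \cite[\S4.3]{Be1}. So the cover splits over a larger polydisc, which is a contradiction. Hence $\rho_0=1$. \qed

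\section{Proof of the main theorem}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:cons}}

\subsubsection{} Suppose that $\FF\in\CC_K$ is nonzero and that $\Psi\FF=0$. By (I), the category $\CC_K$ is a direct factor of $\Shv_\Nilp(\Bun_{G,K})$. Therefore it is stable under perverse truncation and under passage to perverse subobjects.

The perverse $t$-structure is separated \cite[\S1.1]{AGKRRV1}, so some perverse cohomology sheaf of $\FF$ is nonzero. That sheaf has a nonzero constructible subobject $\FF'$. To find one, take such a subobject on a quasi-compact open substack, and form the image of its perverse $!$-extension.

We have $\FF'\in\CC_K$, and $\Psi\FF'=0$ by $t$-exactness. By \S\ref{sss:pullback}, the pullback of $\FF'$ to $\YY_K$ is Hecke-lisse over $R$. It is nonzero, constructible and killed by $\Psi$. This contradicts Lemmas \ref{lem:transitivity} and \ref{lem:generic}. \qed

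\subsection{Construction of the inverse}\label{ss:inverse}

\subsubsection{Kernels} Over any of $k$, $R$ and $K$, a sheaf $\NN$ on $\Bun_G\times\Bun_G$ defines a functor
\[
\NN\circ\FF=\mathrm{pr}_{2,!}(\mathrm{pr}_1^*\FF\otimes\NN).
\]
The kernel $\Delta_!\ee$ defines the identity functor. By base change and the projection formula, the kernel
\[
\UU=(\id\boxtimes\PP)(\Delta_!\ee)
\]
defines $\PP$. Over either field, write $\ev(\FF,\cA)=\Gamma_c(\Bun_G,\FF\otimes\cA)$, so that
\[
(\cA_1\boxtimes\cA_2)\circ\FF=\ev(\FF,\cA_1)\otimes\cA_2.
\]

\subsubsection{} By (II), the generic fiber of $\UU$ is an object $u\in\Shv(\Bun_{G,K})\otimes\CC_K$. By (III) and \S\ref{sss:hecke}, the kernel $\UU$ over $R$ is ULA. Exterior products of ULA objects are ULA, so
\[
\UU=(j_*\otimes j_*)(u),\qquad\UU_k=(\Psi\otimes\Psi)(u).
\]
Define a functor
\[
\Theta:\Shv_\HL(\Bun_{G,k})\to\CC_K,\qquad\Theta(\GG)=\big(\ev(\GG,\Psi(-))\otimes\id\big)(u).
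\]

\begin{proposition}\label{prop:inverse}
The functors $\Psi$ and $\Theta$ are mutually inverse.
\end{proposition}

\subsubsection{Proof} For $\GG\in\Shv_\HL(\Bun_{G,k})$ we have
\[
\Psi\Theta(\GG)=\UU_k\circ\GG=\PP(\GG)=\GG.
\]

Now let $\FF\in\CC_K$. For any sheaf $\cA$ on $\Bun_{G,K}$, the $!$-pushforward of $\FF_R\otimes\cA_R$ is a sheaf on $\mathrm{Spec}\,R$. Its specialization map is a natural morphism
\[
\ev(\Psi\FF,\Psi\cA)\to\ev(\FF,\cA).
\]
Applying this to the first factor of $u$ gives a morphism
\[
\beta:\Theta\Psi(\FF)\to\UU_K\circ\FF=\FF.
\]

We claim that $\Psi(\beta)$ is the canonical map from the special fiber of $\UU\circ\FF_R$ to the nearby cycles of its generic fiber. Both maps are defined, naturally and continuously, for any object in place of $u$. On an exterior product $\cA_1\boxtimes\cA_2$, both are the specialization map for $\cA_1$ tensored with the identity of $\Psi\cA_2$. This proves the claim.

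But $\UU\circ\FF_R=\PP(\FF_R)$ is ULA, so the canonical map is an isomorphism. By Theorem \ref{thm:cons}, $\beta$ is an isomorphism. \qed

\subsection{End of the proof}

\subsubsection{Proof of Theorem \ref{thm:main}} Compose $\Theta$ with the equivalence of (I). The result is an equivalence by Proposition \ref{prop:inverse}. It is $\QCoh(\LS_\LG)$-linear because $\Psi$ is. By (III) and \S\ref{sss:hecke}, we have
\[
\Psi(\PP(\Poinc_K))\simeq\PP(\Poinc_k).
\]
So $\PP(\Poinc_k)$ is sent to the structure sheaf. \qed

\subsubsection{Proof of Corollary \ref{cor:eigen}} The category of eigensheaves with eigenvalue $\sigma$ is
\[
\Shv_\HL(\Bun_{G,k})\underset{\QCoh(\LS_\LG)}{\otimes}\Vect,
\]
where the tensor product is taken along $\sigma$. The adjoint bundle of an irreducible local system has no nonzero nilpotent horizontal section. So $\ICoh_\Nilp$ agrees with $\QCoh$ on the component of $\sigma$, and Theorem \ref{thm:main} identifies this tensor product with $\Vect$. A generator is obtained by applying $\Psi$ to the perverse eigensheaf over $K$. It is perverse because $\Psi$ is $t$-exact, and nonzero by Theorem \ref{thm:cons}. \qed

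\end{document}
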